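# Greedy two-choice allocation on the cycle: a square-root gap and a Brownian limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each ball picks a uniformly random edge of the $n$-cycle and joins the less loaded endpoint. We prove that the gap between the largest and smallest load is $O(\sqrt n)$, in every moment and after any number of balls. The best previous bounds were $O(n\log n)$ at all times and $O(n)$ in equilibrium. We also prove that the rescaled equilibrium load profile converges to a centred Brownian bridge. This settles the conjectures on the order of the gap and on the scaling limit recorded by Bansal and Feldheim.

## 1. Introduction

The bins are the vertices of the cycle $\mathbb Z_n$, $n\ge3$, and start empty. Each ball picks an independent uniform edge and joins its less loaded endpoint. Ties are broken by a fair coin. Write $h_v$ for the loads, $\bar h$ for their average, and $\operatorname{Gap}(m)=\max_v h_v-\min_v h_v$ after $m$ balls.

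The loads modulo additive constants form a Markov chain. The flat state is reachable from every state. One step changes $\sum_v(h_v-\bar h)^2$ by $1-\frac1n-\frac1n\sum_v|h_{v+1}-h_v|$ in expectation. By Foster's criterion, the chain has a unique stationary law $\nu_n$.

### Previous results

Graphical allocation was introduced by Kenthapadi and Panigrahy [KP]. The standard tool for heavily loaded processes with restricted or outdated information is the exponential potential of Peres, Talwar and Wieder [PTW]. For example, Los and Sauerwald [LS] use it to obtain the optimal gap for batched allocation. The method needs a bias against heavy bins, and on the cycle the guaranteed bias is only of order $1/n$. The best known results for the cycle are:

- $\operatorname{Gap}(m)=O(n\log n)$ with high probability, for every $m$ [PTW].
- $\mathbb E_{\nu_n}\operatorname{Gap}=O(n)$, by Olesker-Taylor, Sauerwald and Zanetti [OSZ].
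- $\mathbb E\operatorname{Gap}(m)\ge c\min\{\sqrt n,(m/n)^{1/4}\}$, by Okechukwu [O1]. That paper also proves $O(\sqrt n\log n)$ for a smoothed rule over polynomial time horizons, and leaves $O(\sqrt n)$ for the greedy rule open.

Bansal and Feldheim [BF] record two conjectures: that the gap is $\Theta(\sqrt n)$, and that the rescaled loads have a Brownian limit. The order $\sqrt n$ is known for the linear process in which the two endpoint loads are averaged [ANS, K]. Strategies that use global information achieve polylogarithmic gaps [BF, O2].

### New results

**Theorem 1.** For every $p\ge1$ there is a constant $C_p$ such that, for all $n\ge3$ and $m\ge0$,
$$\big(\mathbb E\operatorname{Gap}(m)^p\big)^{1/p}\le C_p\sqrt n .$$
The same bound holds under $\nu_n$.

Together with [O1], this gives $\mathbb E\operatorname{Gap}(m)=\Theta(\sqrt n)$ for all $m\ge n^3$.

Let $H_n\in C(\mathbb R/\mathbb Z)$ interpolate linearly the values $H_n(v/n)=(h_v-\bar h)/\sqrt n$. Let $\beta$ be a standard Brownian bridge on $[0,1]$.

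**Theorem 2.** There is $\sigma\in(0,\infty)$ such that, under $\nu_n$ and in the uniform topology,
$$H_n\Rightarrow\sigma\Big(\beta-\int_0^1\beta\Big).$$
Consequently $\operatorname{Gap}/\sqrt n$ converges, in law and with all moments, to $\sigma(\max\beta-\min\beta)$. In particular,
$$\mathbb E_{\nu_n}\operatorname{Gap}\sim\sigma\sqrt{\pi n/2},\qquad \mathbb E_{\nu_n}(\max_v h_v-\bar h)\sim\sigma\sqrt{\pi n/8}.$$

### Method

In place of the loads, we study the time at which each bin receives its $k$-th ball. These times obey a Lipschitz recursion in $k$, driven by independent exponential variables, whose Jacobian is doubly stochastic (Section 2).

The linearized recursion is a diffusion that can cross a vertex only when that vertex is "active". The main difficulty is to rule out long inactive periods without knowing the stationary law. We do this by comparing the process with a chain of younger and slightly more tilted copies of itself (Sections 3 and 4). Heat kernel estimates then give Theorem 1 (Section 5), and homogenization gives Theorem 2 (Section 6).

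Several ideas come from elsewhere. A doubly stochastic description of the influence of one extra ball appears in [O1] and suggested our linearization. Lemma 6 is a discrete form of Sturm's zero-number principle [A]. Lemma 7 adapts the potential of [PTW]. Studying fluctuations through a linearized equation follows Naddaf and Spencer [NS]. Section 5 uses a weighted Nash argument (compare [MO]) and the averaged gradient estimate of Delmotte and Deuschel [DD].

### Conventions

Constants $c,C,C_p$ never depend on $n$. Sequences on $\mathbb Z_n$ are viewed as $n$-periodic sequences on $\mathbb Z$. For such sequences, $|\cdot|$, $\langle\cdot,\cdot\rangle$ and unrestricted sums refer to one period. The norm $\|\cdot\|_p$ is the $L^p$ norm of a random variable.

An event holds *with overwhelming probability* (w.o.p.) in $T$ if it fails with probability at most $C_pT^{-p}$ for every $p$, uniformly in all other parameters.

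We use the Poincaré inequality for a Lipschitz function $f$ of independent standard exponential variables [BH]:
$$\|f-\mathbb Ef\|_p\le Cp\,\big\|\,|\operatorname{grad}f|\,\big\|_p\qquad(p\ge2).\tag{1}$$
In particular, $\mathbb Ee^{\alpha(f-\mathbb Ef)}\le2$ whenever $|\alpha|\sup|\operatorname{grad}f|\le c$.

## 2. Arrival times

### 2.1 The recursion

Let each edge ring at rate one. This does not change $\nu_n$. Vertex $v$ then receives balls at rate
$$\lambda_v(h)=\tfrac12\sum_{u=v\pm1}\big(\mathbf 1_{h_u\ge h_v}+\mathbf 1_{h_u>h_v}\big)\le2 .$$
By the random time change representation [EK, Ch. 6], we may write $h_v(t)=N_v\big(\int_0^t\lambda_v(h(s))\,ds\big)$ with independent unit Poisson processes $N_v$. Their spacings $\eta_v^k$, $k\ge1$, are independent standard exponentials.

Let $\theta_v^k$ be the time at which $h_v$ reaches *level* $k$. Call $\{x,x+1\}$ edge $x$, and put
$$y_x^k=\theta_x^k\vee\theta_{x+1}^k,\qquad \mu(s,t,y)=\tfrac12(s-y)_++\tfrac12\big(s-(y\vee t)\big)_+ .$$
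Integrate $\lambda_v$ over $[\theta_v^{k-1},\theta_v^k]$. With $(y,\eta,\theta,y^+)=(y^{k-1},\eta^k,\theta^k,y^k)$, this gives
$$\eta_v=\underbrace{\mu(\theta_v,\theta_{v-1},y_{v-1})}_{l_v}+\underbrace{\mu(\theta_v,\theta_{v+1},y_v)}_{r_v},\qquad y_x^+=\max(y_x,\theta_x,\theta_{x+1}).\tag{2}$$
We call this *step* $k$. One may think of vertex $v$ as splitting the mass $\eta_v$ into a left share $l_v$ and a right share $r_v$.

A *profile of slope* $\rho$ is a real sequence $y$ such that $y_x-\rho x$ is periodic. We use (2) for arbitrary profiles and positive periodic $\eta$.

To see that it is well defined, note that the equation at $v$ determines $\theta_v$ as a nondecreasing function of $\theta_{v\pm1},y_{v-1},y_v,\eta_v$. This function is Lipschitz. It is $\frac12$-Lipschitz in $(\theta_{v-1},\theta_{v+1})$ for the maximum norm, because $\mu(s+\delta/2,t+\delta,y)\ge\mu(s,t,y)$ for $\delta\ge0$. So (2) has a unique solution $\theta$ of slope $\rho$, and this solution is monotone in $(y,\eta)$. Iterating the contraction gives, for two inputs,
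$$|\tilde\theta_v-\theta_v|\le C\sum_{u\in\mathbb Z}2^{-|u-v|}\big(|\tilde y_u-y_u|+|\tilde\eta_u-\eta_u|\big).\tag{3}$$
Adding a constant to $y$ adds the same constant to $\theta$ and $y^+$.

Write $(\nabla y)_v=y_v-y_{v-1}$ and $(\nabla^+F)_x=F_{x+1}-F_x$. The *gradient* is $\xi=\nabla y$. The *current* is $F_v=(l_v-r_v)/2$, so $|F_v|\le\eta_v/2$.

An edge with value $y$ and endpoint times $s\le t$ receives the shares $\frac12(s-y)_+$ and $(t-y)_+-\frac12(s-y)_+$. Hence
$$y_x^+=y_x+r_x+l_{x+1}=y_x+\tfrac12(\eta_x+\eta_{x+1})+(\nabla^+F)_x,\tag{4}$$
$$y_{v-1}\vee\theta_v=\min(y_{v-1}+2l_v,\ y_{v-1}^+),\qquad y_v\vee\theta_v=\min(y_v+2r_v,\ y_v^+).\tag{5}$$

Call $v$ *active* in a step if $\theta_v>y_{v-1}\vee y_v$.

**Lemma 3.**

(a) If $v$ is inactive, then $\eta_v\le|\xi_v|$ and $F_v=\operatorname{sgn}(\xi_v)\eta_v/2$.

(b) If $v$ is active, then $\eta_v>|\xi_v|/2$.

(c) If $\xi_v\ge\eta_v$, then $F_v\ge\eta_v/6$.

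*Proof.* The share that $v$ gives to an edge of value $y$ lies between $\frac12(\theta_v-y)_+$ and $(\theta_v-y)_+$. This gives (a) and (b). In (c), either $r_v=0$, or $2l_v\ge\theta_v-y_{v-1}\ge r_v+\xi_v\ge2r_v+l_v$. In both cases $l_v\ge2r_v$. ∎

### 2.2 Linearization

A *tie* is an equality between $\theta_v$ and one of $\theta_{v+1},y_{v-1},y_v$. For fixed $y$, the map $\theta\mapsto\eta$ is Lipschitz, so ties occur only for a null set of $\eta$. Away from ties, the step is locally affine.

Let $J$ and $\mathcal F$ be the derivatives of $y^+$ and $F$ with respect to the profile $y$. Let $B$ be the derivative of $y^+$ with respect to $\eta$. By (4), $Jw=w+\nabla^+\mathcal Fw$. Monotonicity, (3) and (4) show that:

- $J$ is doubly stochastic on $\mathbb Z_n$;
- $B$ has column sums one, and $0\le B(x,v)\le C2^{-\operatorname{dist}(x,v)}$.

In particular, $J$ and $B$ have Euclidean operator norms at most $1$ and $C$.

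**Lemma 4.** Suppose there are no ties. Let $w$ be a profile of slope $\delta$, and put $f=\mathcal Fw$.

(a) With $\zeta_x=w_x-\delta x$ and $\zeta_x^+=(Jw)_x-\delta x$,
$$|f|^2+\sum_{v\text{ active}}(\nabla w)_v^2\le C\Big(|\zeta|^2-|\zeta^+|^2+2\delta\sum_vf_v\Big).$$

(b) There is a stochastic kernel $P$ on $\mathbb Z$, independent of $w$, with $\sum_{u\in\mathbb Z}uP(v,u)=v$ and $P(v,u)\le C3^{-|u-v|}$, such that $W+f=PW$ whenever $\nabla^+W=w$.

*Proof.* (a) Let $\phi$ be the derivative of $\theta$ in direction $w$. Consider edge $x$, with endpoints $u,v$ ordered so that $\theta_u<\theta_v$. Let $m_u,m_v$ be the derivatives of the shares it receives. There are three cases.

- If $\theta_v<y_x$, then $m_u=m_v=0$. Put $d_x=0$.
- If $\theta_u<y_x<\theta_v$, then $m_u=0$ and $m_v=\phi_v-w_x$. Put $d_x=(\phi_v-w_x)^2$.
- If $y_x<\theta_u$, then $m_u=\frac12(\phi_u-w_x)$ and $m_v=\phi_v-\frac12(w_x+\phi_u)$. Put $d_x=\frac12\big[(\phi_u-w_x)^2+(\phi_v-w_x)^2+(\phi_v-\phi_u)^2\big]$.

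In each case $(Jw)_x=w_x+m_u+m_v$, and
$$(Jw)_x^2-w_x^2+d_x=2(\phi_um_u+\phi_vm_v)=2(\phi_{x+1}f_{x+1}-\phi_xf_x).$$
Subtract $2\delta x\,((Jw)_x-w_x)=2\delta x(f_{x+1}-f_x)$ and sum over a period. This gives
$$\sum_xd_x=|\zeta|^2-|\zeta^+|^2+2\delta\sum_vf_v .$$
Finally, $f_v^2\le Cd_v$ for every $v$, and $(\nabla w)_v^2\le C(d_{v-1}+d_v)$ for active $v$.

(b) Put $W^+=W+f$. For inactive $v$ we have $W_v^+=W_v$. Call a neighbour $u$ of $v$ *earlier* if $\theta_u<\theta_v$. For active $v$, both expressions in (5) equal $\theta_v$, and the second entry of a minimum is used exactly when the corresponding neighbour is earlier. Differentiating gives
$$W_v^+=\begin{cases}\frac14(W_{v-1}+2W_v+W_{v+1})&\text{if no neighbour is earlier},\\ \frac13(W_{v\pm1}^++W_v+W_{v\mp1})&\text{if only }v\pm1\text{ is earlier},\\ \frac12(W_{v-1}^++W_{v+1}^+)&\text{if both are earlier}.\end{cases}\tag{6}$$
Substitute repeatedly for $W^+$ on the right. The substitutions move away from $v$, and each one after the first carries a factor at most $1/3$. Since $W^+$ grows at most quadratically, this yields $W^+=PW$ with the stated decay. The equations hold for $W_v=W_v^+=v$, so $P(v,\cdot)$ has mean $v$. ∎

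**Lemma 5.** Let $y^k,\tilde y^k$ solve (2) with the same noise, from initial profiles independent of that noise. Let $\nabla^+W=\tilde y^0-y^0$. Almost surely,
$$\sum_{k=1}^b(\tilde F_v^k-F_v^k)=\mathrm E_QW_Q-W_v,\tag{7}$$
where $Q$ has a noise-dependent law on $\mathbb Z$ with mean $v$ and variance at most $Cb$. In particular, if $\tilde y^0-y^0$ equals $z$ plus a constant, then
$$\Big|\sum_{k=1}^b(\tilde F_v^k-F_v^k)\Big|\le C\sum_{x\in\mathbb Z}\frac{|z_x|}{1+(x-v)^2/b}.\tag{8}$$

*Proof.* At each step, integrate Lemma 4(b) along the segment between the two profiles. By Fubini's theorem, almost surely almost every point of this segment is free of ties. The averaged kernels have zero drift and bounded variance, and composing them gives (7). The coefficient of $z_x$ in (7) is at most $\mathrm P_Q(|Q-v|\ge|x-v|)$ in absolute value. Chebyshev's inequality gives (8). ∎

### 2.3 The highest local maximum cannot rise

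**Lemma 6.** Let $\tilde y$ have larger slope than $y$, and update both with the same $\eta$. Assume $\tilde y_x\ne y_x$ and $\tilde y_x^+\ne y_x^+$ for all $x$. Let $\nabla^+W=\tilde y-y$ and $W^+=W+\tilde F-F$, so that $\nabla^+W^+=\tilde y^+-y^+$. If $W^+$ has a local maximum of height $A$, then $W$ has a local maximum of height at least $A$.

*Proof.* Extend $W$ to $\mathbb R$ by linear interpolation. We first claim that at a local maximum $v$ of $W^+$,
$$W_v^+\le\max_{[v-1/2,\,v+1/2]}W .$$
Suppose not. Let $L$ and $R$ be the two quantities in (5). Since $W_v^+>W_v$, we have $\tilde l_v>l_v\ge0$ and $r_v>\tilde r_v\ge0$. Therefore $\tilde L=\tilde\theta_v\le\tilde R$ and $R=\theta_v\le L$.

On passing from $y$ to $\tilde y$, the two entries of the minimum defining $L$ change by $2W_v^+-W_v-W_{v-1}$ and $W_v^+-W_{v-1}^+$. Both are positive, so $\tilde L>L$. The entries defining $R$ change by $W_{v+1}+W_v-2W_v^+$ and $W_{v+1}^+-W_v^+$. Both are negative, so $\tilde R<R$. Thus $\tilde L>L\ge R>\tilde R\ge\tilde L$, a contradiction.

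Exchanging $y$ and $\tilde y$ in this argument gives the corresponding claim for local minima.

Since $W^+\to+\infty$ in both directions, a local maximum of height $A$ has a lower local minimum on each side. The two claims give real points $x_-\le x\le x_+$ with $W(x_\pm)<A\le W(x)$. Now maximize $W$ over $[x_-,x_+]$. ∎

It follows that, for profiles of different slopes, the order $\nabla y\le\nabla\tilde y$ is preserved by a step. Otherwise, after subtracting a suitable constant from $\tilde y$, the function $W^+$ would have a local maximum while $W$ is convex.

## 3. Rough estimates for tilted solutions

Start (2) from $y_x^0=\rho x$. The allocation process is the case $\rho=0$. Put
$$t_k=\frac1n\sum_{i\le k}\sum_v\eta_v^i,\qquad z_x^k=y_x^k-\rho x-t_k,\qquad j_T(\rho)=\frac1T\,\mathbb E\sum_{k=1}^TF_0^k .$$
The sequence $z^k$ is periodic, has sum zero, and has a translation-invariant law. By reflection, $j_T$ is odd. By (7) with quadratic $W$, it is nondecreasing and $C$-Lipschitz.

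Let $\bar F_v$ be the conditional mean of the next current, given the present profile. Then $|\bar F_v|\le\frac12$, and Lemma 3 gives
$$\operatorname{sgn}(\xi_v)\bar F_v\ge\tfrac12-(1+|\xi_v|/2)e^{-|\xi_v|/2}.\tag{9}$$
By (4), the increment of $z_x$ has conditional mean $(\nabla^+\bar F)_x$ and uniformly exponential tails. Summation by parts gives
$$\mathbb E(z_0^{k+1})^2\le\mathbb E(z_0^k)^2-2\,\mathbb E\big[\bar F_0(\xi_0^k-\rho)\big]+C .$$
Sum over $k<T$, and use $\bar F_0\xi_0\ge|\xi_0|/2-C$ and $\mathbb E\xi_0^k=\rho$. We obtain $j_T(\rho)\ge\frac12-C/\rho$ for $\rho>0$.

Fix an absolute constant $\rho_0$ with $j_T(\rho_0)\ge\frac14$ for all $T$ and $n$. **All solutions of (2) below have slopes in $[-\rho_0,\rho_0]$.**

**Lemma 7.** For all $T\ge1$ and $p\ge2$, $\ \|z_x^T\|_p\le C_pT^{1/3}$.

*Proof.* Let $L=\min(n,\lceil T^{1/3}\rceil)$ and $\alpha=\pm c_0/L$, with $c_0$ a small constant. Put $\Phi_k=\mathbb Ee^{\alpha z_0^k}$. We have
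$$\alpha\bar F_v(\nabla e^{\alpha z})_v\ge\tfrac{|\alpha|}4|(\nabla e^{\alpha z})_v|-C\alpha^2e^{\alpha z_v}.$$
This follows from (9) when $|(\nabla z)_v|$ exceeds a large constant, and from Taylor's formula otherwise. Expanding the exponential and summing by parts, we get
$$\Phi_{k+1}\le(1+C\alpha^2)\Phi_k-\tfrac{|\alpha|}4\,\mathbb E|(\nabla e^{\alpha z^k})_0| .$$

Let $\bar z^k$ be the average of $z_0^k,\dots,z_{L-1}^k$. One of these satisfies $\alpha z_x^k\le\alpha\bar z^k$. Hence
$$\Phi_k\le\mathbb Ee^{\alpha\bar z^k}+L\,\mathbb E|(\nabla e^{\alpha z^k})_0| .$$
If $L=n$, then $\bar z^k=0$. Otherwise $\bar z^k$ is centred, and the operator bounds on $J$ and $B$ give $|\operatorname{grad}\bar z^k|^2\le Ck/L\le CL^2$ for $k\le T$. In both cases $\mathbb Ee^{\alpha\bar z^k}\le2$, by (1). For small $c_0$ we conclude that
$$\Phi_{k+1}\le\Big(1-\frac{|\alpha|}{8L}\Big)\Phi_k+\frac{|\alpha|}{2L}.$$
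So $\Phi_T\le4$ for both signs of $\alpha$. ∎

**Lemma 8.** There is an odd, nondecreasing, $C$-Lipschitz function $j$, which may depend on $n$, such that $j(\rho_0)\ge\frac14$ and
$$\Big\|\sum_{k=1}^TF_v^k-Tj(\rho)\Big\|_p\le C_pT^{11/12}\qquad(T\ge1,\ p\ge2).$$

*Proof.* Compare the total current during steps $a+1,\dots,a+b$ with that of the solution restarted from $\rho x$ at level $a$. By (8) and Lemma 7, the difference has $L^p$ norm at most $C_pb^{1/2}a^{1/3}$.

Taking $a=b$ gives $|j_{2b}-j_b|\le Cb^{-1/6}$. So along powers of two, $j_b$ converges to a function $j$ with the stated properties, and $|j_b-j|\le Cb^{-1/6}$.

Now split the $T$ steps into blocks of length $b$, a power of two of order $T^{5/6}$. The restarted block currents are independent, with mean $bj_b(\rho)$ and $L^p$ norm at most $C_pb$. By the Marcinkiewicz–Zygmund inequality, the total error is at most
$$C_p\big(Tb^{-1/2}T^{1/3}+\sqrt{Tb}+Tb^{-1/6}+b\big)\le C_pT^{11/12}.\qquad∎$$

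## 4. Every vertex is often active

Let $\xi^k[a,\rho]$ be the gradient at level $k$ of the solution started from $\rho x$ at level $a$. All these solutions use the same noise. The next lemma turns the rough estimates into an exact pointwise comparison.

**Lemma 9.** Suppose that $j(\rho')-j(\rho)\ge T^{-1/20}$, $\ 0\le a'-a\le T$, and $T\le k-a'\le2T$. Then for each $v$, w.o.p. in $T$,
$$\xi_v^k[a,\rho]\le\xi_v^k[a',\rho'] .$$

*Proof.* We may take $v=0$ and $T$ large. Put $\delta=\rho'-\rho\ge cT^{-1/20}$ and $M=T^{2/5}$. After subtracting a constant, the second solution minus the first has the form
$$w_x^i=\delta x+\hat z_x^i,\qquad\|\hat z_x^i\|_p\le C_pT^{1/3}\qquad(a'\le i\le k).$$
By Lemmas 7 and 8 and Markov's inequality, the following hold w.o.p.:

1. $|\hat z_x^{a'}|\le M+\delta|x|/2$ for all $x\in\mathbb Z$.
2. $|w_{-1}^k|\le M$ and $|w_0^k|\le M$.
3. During steps $a'+1,\dots,k$, the total current at $0$ of the second solution exceeds that of the first by at least $\frac12T^{19/20}$.

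For item 1, the union bound over $x$ is at most $C_p(M/\delta)(T^{1/3}/M)^p$.

Suppose these hold but $w_{-1}^k>w_0^k$. Choose $\gamma$ strictly between these two numbers and different from every $w_x^i$. Then $|\gamma|\le M$.

Define $W^{a'}$ by $W_0^{a'}=0$ and $\nabla^+W^{a'}=w^{a'}-\gamma$. Obtain $W^i$ for $i>a'$ by adding the differences of the currents. Then $W^k$ has a local maximum at $0$, of height at least $\frac12T^{19/20}$. By repeated use of Lemma 6, $W^{a'}$ has a local maximum at least as high, say at $u$.

At this point $w_{u-1}^{a'}>\gamma>w_u^{a'}$, so item 1 forces $|u|\le4M/\delta$. For $|x|\le4M/\delta$, item 1 also gives $|w_x^{a'}-\gamma|\le8M$. Hence
$$W_u^{a'}\le32M^2/\delta\le CT^{17/20},$$
a contradiction. ∎

Put $\varepsilon_T=\sum_{i\ge0}(2^iT)^{-1/20}$. Fix absolute constants $\rho_1>0$ and $T_0$ with $j(\rho_1)\le\frac1{20}$ and $\varepsilon_{T_0}\le\frac1{20}$.

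**Lemma 10.** Let $|\rho|\le\rho_1$ and $T\ge T_0$. Choose $\rho^\pm$ with $j(\rho^\pm)=j(\rho)\pm\varepsilon_T$. For each $v$, $a\ge0$ and $k\in[a+T,a+2T]$, w.o.p. in $T$,
$$\xi_v^k[a,\rho^-]\le\xi_v^k[0,\rho]\le\xi_v^k[a,\rho^+].$$

*Proof.* Put $S_i=2^iT$ and $a_i=a+T-S_i$. By continuity of $j$, choose slopes $\rho^{(i)}$ with $j(\rho^{(i)})=j(\rho)+\varepsilon_{S_i}$ and $\rho^{(0)}=\rho^+$. Let $I$ be the last index with $a_I\ge0$, so that $a_I<S_I$.

Lemma 9, at the scales $S_I,\dots,S_0$, gives in turn the inequalities
$$\xi_v^k[0,\rho]\le\xi_v^k[a_I,\rho^{(I)}]\le\dots\le\xi_v^k[a_0,\rho^{(0)}].$$
The total failure probability is at most $C_p\sum_iS_i^{-p}\le C_pT^{-p}$. The lower bound follows by reflection. ∎

Lemmas 7 and 10 show that $|\xi_v^k[0,\rho]|\le T$ w.o.p., uniformly in $k$. (For $k<T$, use Lemma 7 alone.) Therefore
$$\|\xi_v^k[0,\rho]\|_p\le C_p\qquad(|\rho|\le\rho_1).\tag{10}$$

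For each vertex $v$, cut the levels $0,1,2,\dots$ between $k-1$ and $k$ whenever $v$ is active at step $k$. Call the resulting intervals *stretches*. Let $\tau_v^k\ge1$ be the number of levels in the stretch containing $k$.

**Proposition 11.** For the solution started from $\rho x$ with $|\rho|\le\rho_1$, we have $\|\tau_v^k\|_p\le C_p$ for all $v,k,p$.

*Proof.* It suffices to show that, w.o.p. in $N$, vertex $v$ is active at least once in any given $N$ consecutive steps.

*Runs of one sign.* Suppose $\xi_v^{k-1}\ge\eta_v^k$ for all $k\in(a,a+2T]$. Outside the exceptional events of Lemma 10, we also have $\xi_v^{k-1}[a,\rho^+]\ge\eta_v^k$ for all $k\in(a+T,a+2T]$. By Lemma 3(c), the total current of that tilted solution in these $T$ steps is at least $\frac16\sum_k\eta_v^k$.

This sum exceeds $T/7$ w.o.p. On the other hand $j(\rho^+)\le\frac1{10}$, so by Lemma 8 the current is below $T/8$ w.o.p. Hence w.o.p. the run does not occur. The same holds for the opposite sign.

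*Sign changes.* If $\xi_v$ changes sign in a step, then the lower edge gains more than $|\xi_v|$. By (4), this has conditional probability at most $(1+|\xi_v|)e^{-|\xi_v|}$. The event $\eta_v>|\xi_v|$ has conditional probability $e^{-|\xi_v|}$ and makes $v$ active.

Let $\lambda=N^{1/4}$. Within the given $N$ steps, let $U_k$ count the sign changes up to step $k$ that start from $|\xi_v|\le\lambda-1$. By the two probabilities above,
$$(1+1/\lambda)^{U_k}\,\mathbf 1\{\eta_v^i\le|\xi_v^{i-1}|\text{ at each of the given steps }i\le k\}$$
is a supermartingale. So the probability that $v$ stays inactive and has at least $\lambda^2$ such changes is at most $2^{-\lambda}$. The probability of any sign change from $|\xi_v|>\lambda-1$ is at most $N\lambda e^{1-\lambda}$.

Outside these events, $N$ inactive steps contain a run of one sign of length $2T$, where $T=\lfloor\sqrt N/4\rfloor$. Lemma 3(a), the first part and a union bound finish the proof. ∎

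## 5. The gap

### 5.1 Energy estimates

Write $J_k,\mathcal F_k,B_k$ for the derivatives at step $k$, and define
$$\mathcal E_k(w)=\sum_v\big((\nabla w)_v/\tau_v^k\big)^2 .$$
Let $\chi^k=\partial y^k/\partial\rho$. Thus $\chi_x^0=x$ and $\chi^k=J_k\chi^{k-1}$.

**Lemma 12.** Let $w^a,\dots,w^b$ be periodic.

(a) If $w^k=J_kw^{k-1}$ for $a<k\le b$, then $\sum_{k=a}^b\mathcal E_k(w^k)\le C|w^a|^2$.

(b) If $w^{k-1}=J_k^{\mathsf T}w^k$ for $a<k\le b$, then $\sum_{k=a}^b\mathcal E_k(w^k)\le C|w^b|^2$.

(c) We have $\sum_{k=0}^T\mathcal E_k(\chi^k)\le C\big(n+\sum_{k=1}^T\sum_v(\mathcal F_k\chi^{k-1})_v\big)$.

*Proof.* On each stretch of $v$, intersected with $[a,b]$, write $(\nabla w^k)_v$ as its first value plus a sum of increments, and apply Cauchy–Schwarz. For any sequence of profiles of a common slope, this gives
$$\sum_{k=a}^b\mathcal E_k(w^k)\le C|\nabla w^a|^2+C\sum_{k=a+1}^b\Big(|w^k-w^{k-1}|^2+\sum_{v\text{ active at step }k}(\nabla w^{k-1})_v^2\Big).$$
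Parts (a) and (c) now follow from Lemma 4(a) by telescoping.

For (b), put $q=w^{k-1}=J_k^{\mathsf T}w^k$. Then
$$|w^k-J_kq|^2+\big(|q|^2-|J_kq|^2\big)=|w^k|^2-|q|^2 .$$
Apply Lemma 4(a) to $q$. The $k$-th summand above is then at most $C(|w^k|^2-|w^{k-1}|^2)$, which also telescopes. ∎

Let $|\rho|\le\rho_1$. Since $\mathbb E(\nabla\chi^k)_v=1$, Proposition 11 and Cauchy–Schwarz give $\mathbb E\,\mathcal E_k(\chi^k)\ge cn$. The right side of (c) has mean $Cn(1+Tj_T'(\rho))$. So for all $T$ above an absolute constant,
$$c\le j_T'(\rho)\le C,\qquad\text{and hence}\qquad j(\rho)\ge c\rho\quad(0\le\rho\le\rho_1).\tag{11}$$

### 5.2 Heat kernel decay

From now on $\rho=0$. For $0\le s\le k$, let $K^{k,s}=J_kJ_{k-1}\cdots J_{k-s+1}$. Let $\mathbf e_x$ be the unit vector at $x$.

**Lemma 13.** Put $u_s=|(K^{k,s})^{\mathsf T}\mathbf e_0-\frac1n|^2$. For $1\le s\le k$ and every $p$,
$$\|u_s\|_p\le C_p\,s^{-1/2}\min(1,n^2/s).$$

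*Proof.* The vector $\psi=(K^{k,s})^{\mathsf T}\mathbf e_0$ is a probability vector, and $u_s\le1$ is nonincreasing in $s$. Put
$$\tau_x^*=\sup_{L\ge1}\frac1L\sum_{i=1}^L(\tau_{x+i}^{k-s})^2,\qquad Z_s=\sum_x\psi_x\tau_x^*,\qquad G_s=\mathcal E_{k-s}(\psi).$$
By Jensen's inequality, $Z_s^p\le\sum_xK^{k,s}(0,x)(\tau_x^*)^p$. Average over translations and use that the columns of $K^{k,s}$ sum to one. This gives $\mathbb EZ_s^p\le\mathbb E(\tau_0^*)^p$. The last quantity is at most $C_p$, by the maximal ergodic theorem and Proposition 11.

Suppose $b=\psi_x-\frac1n>0$. Let $L\ge1$ be minimal with $\psi_{x+L}-\frac1n\le b/2$. Since $\psi$ has mass one, $L\le2/b$. Cauchy–Schwarz gives $b^2/4\le L\tau_x^*G_s$, so $b^3\le8\tau_x^*G_s$. As $u_s=\sum_x\psi_x(\psi_x-\frac1n)$, Jensen's inequality yields
$$u_s^3\le8Z_sG_s .$$
Cauchy–Schwarz around the whole cycle also gives
$$u_s\le n(\max\psi-\min\psi)^2\le n^2Z_sG_s .$$

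Suppose $2s\le k$, and let $\bar Z$ be the average of $Z_i$ over $s<i\le2s$. Lemma 12(b) gives $\sum_{s<i\le2s}G_i\le Cu_s$. So some $i$ in this range has $Z_iG_i\le C\bar Zu_s/s$. Consequently
$$u_{2s}^3\le C\bar Zu_s/s,\qquad u_{2s}\le Cn^2\bar Zu_s/s .$$

For $p\ge6$, put $A_s=\sqrt s\,\|u_s\|_p$. The first inequality and Hölder's inequality give $A_{2s}^3\le C_pA_s$. So $A_s$ is bounded along powers of two, and by monotonicity of $u_s$ for all $s$. The second inequality then supplies the factor $n^2/s$. ∎

### 5.3 Increments

Let $N\ge1$ be arbitrary. Let $\kappa$ be uniform on $\{1,\dots,N\}$ and independent of the noise.

**Lemma 14.** For $q\ge3$ and $1\le\ell\le n$, uniformly in $N$,
$$\mathbb E|z_\ell^\kappa-z_0^\kappa|^q\le C_q\,n^{q/2}(\ell/n)^{5/4}.$$

*Proof.* The variable $X=z_\ell^\kappa-z_0^\kappa$ is centred given $\kappa$. By the chain rule,
$$|\operatorname{grad}X|^2\le C+C\sum_{S=1,2,4,\dots}V_S,\qquad V_S=\sum_{S\le s<2S,\ s<\kappa}\big|(K^{\kappa,s})^{\mathsf T}(\mathbf e_\ell-\mathbf e_0)\big|^2 .$$
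Lemma 13 gives
$$\|V_S\|_p\le C_pS^{1/2}\min(1,n^2/S).\tag{12}$$
By (1), it follows that $\|X\|_p\le C_p\sqrt n$ for every $p$.

For a second estimate, Cauchy–Schwarz gives $V_S\le Y_S\sum_{v=1}^\ell(\tau_v^\kappa)^2$, where
$$Y_S=\sum_{v=1}^\ell\ \sum_{S\le s<\kappa}\ \sum_x\Big(\frac{(\nabla K^{\kappa,s}\mathbf e_x)_v}{\tau_v^\kappa}\Big)^2 .$$
Use translation invariance, and group the terms by the source level $i=\kappa-s$. Lemma 12(a) gives
$$\mathbb EY_S\le\frac{\ell}{nN}\sum_{i=1}^N\sum_x\mathbb E\sum_{s\ge S}\mathcal E_{i+s}(K^{i+s,s}\mathbf e_x)\le\frac{C\ell}{nN}\sum_{i=1}^N\mathbb E\sum_x\big|K^{i+S,S}\mathbf e_x-\tfrac1n\big|^2 .$$
The last inner sum is unchanged by transposing the matrix. So Lemma 13 gives $\mathbb EY_S\le C\ell S^{-1/2}$. By Proposition 11 and Hölder's inequality,
$$\|V_S\|_{12/13}\le C\ell^2S^{-1/2}.$$
Interpolating with (12), we get
$$\|V_S\|_{3/2}\le\|V_S\|_{12/13}^{3/5}\|V_S\|_{24}^{2/5}\le C\ell\,(\ell^2/S)^{1/10}.$$

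Use this for $S>\ell^2$, and (12) for $S\le\ell^2$. Then $\sum_S\|V_S\|_{3/2}\le C\ell$, and (1) gives $\|X\|_3\le C\sqrt\ell$. Finally,
$$\mathbb E|X|^q\le(\mathbb E|X|^3)^{5/6}(\mathbb E|X|^{6q-15})^{1/6}\le C_q\,\ell^{5/4}n^{q/2-5/4}.\qquad∎$$

Put $O_k=\max_x|z_x^k|$. Since $\sum_xz_x^k=0$, Lemma 14 and Kolmogorov's chaining criterion give, uniformly in $n$ and $N$,
$$\|O_\kappa\|_q\le C_q\sqrt n,\quad\text{and the interpolations of }z^\kappa/\sqrt n\text{ are tight in }C(\mathbb R/\mathbb Z).\tag{13}$$

### 5.4 Proof of Theorem 1

Call level $k$ *open* at time $t$ if $\min_vh_v(t)<k\le\max_vh_v(t)$. The open levels form an interval whose size is the gap. So, for $q\ge3$,
$$(\operatorname{Gap}-1)_+^q\le C_q\sum_{k\ge1}\sum_{s\ge0}(s+1)^{q-2}\,\mathbf 1\{k\text{ and }k+s+1\text{ are open}\}.$$
If both levels are open at time $t$, then $\min_xy_x^{k+s}\le t<\max_xy_x^k$. The duration of this event is therefore at most
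$$(O_k-s/4)_++(O_{k+s}-s/4)_++\big(s/2-(t_{k+s}-t_k)\big)_+ .$$
The last term has mean at most $se^{-cs}$.

Before the time $T_N=\min_v\theta_v^{N+1}$, only levels up to $N$ are open. Summing and using (13), we get
$$\frac1N\,\mathbb E\int_0^{T_N}(\operatorname{Gap}-1)_+^q\,dt\le C_q(1+\mathbb EO_\kappa^q)\le C_qn^{q/2}.$$
All rates are at most $2$, so $\liminf T_N/N\ge\frac12$ almost surely. The ergodic theorem for Markov chains and Fatou's lemma now give $\mathbb E_{\nu_n}\operatorname{Gap}^q\le C_qn^{q/2}$.

Finally, couple the process started empty with a stationary process $h'$, using the same edges and coins. The greedy update preserves coordinatewise order and commutes with adding integers. So after $m$ balls,
$$h'(m)-\max_vh_v'(0)\le h(m)\le h'(m)-\min_vh_v'(0).$$
Thus $\operatorname{Gap}(m)$ is at most the sum of the gaps of $h'(0)$ and $h'(m)$. Both have the stationary distribution. ∎

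## 6. The Brownian limit

### 6.1 The limiting environment

Let $\omega_v^k\in\{0,1\}^2$ record whether $\theta_v^k<\theta_{v+1}^k$ and whether $v$ is active at step $k$. The equations (6) define the kernel $P$ from $\omega^k$ alone. They make sense for any such array on $\mathbb Z$.

Since $P$ fixes affine functions, $PW-W$ depends only on the second differences of $W$. So if $w^k=J_kw^{k-1}$, then $g^k=\nabla w^k$ and $f^k=\mathcal F_kw^{k-1}$ satisfy
$$g^k=g^{k-1}+\nabla\nabla^+f^k,\qquad f_v^k=\sum_{u\in\mathbb Z}c_{v,u}(\omega^k)\,g_u^{k-1}.\tag{14}$$
The coefficients are translation covariant, continuous in the product topology, and bounded by $C2^{-|u-v|}$.

**Lemma 15.** As $n,k\to\infty$ in any manner, the law of $(\omega_v^{k+i})_{v,i\in\mathbb Z}$ converges locally to a law $\mathbf P$. This law is invariant under space and time shifts, and ergodic under space shifts.

*Proof.* Fix a finite space-time window around $(0,k)$. For large $T$ and $k\ge2T$, restart from the zero profile at level $a=k-\lfloor3T/2\rfloor$.

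By the remark after Lemma 6, the restarted gradient always lies between $\xi[a,\rho^-]$ and $\xi[a,\rho^+]$. By Lemma 10, at each vertex and each level of the window, so does the original gradient w.o.p. The two bounds differ in mean by $\rho^+-\rho^-$, which tends to $0$ as $T\to\infty$ by (11). With (10), this shows that the original and restarted gradients differ by $o(1)$ in $L^1$, uniformly in $n$, $k$ and the vertex.

By (3), the same is true of the differences $\theta_v-\theta_{v+1}$, $\theta_v-y_{v-1}$ and $\theta_v-y_v$, whose signs determine $\omega$. Since all rates are at most $2$, two specified arrival times are within $\varepsilon$ of each other with probability at most $4\varepsilon$. Hence the two environments agree on the window with probability tending to one as $T\to\infty$, uniformly in $n$ and $k$.

The restarted process is a copy of the allocation process started empty. By (4), the time at which a given vertex reaches level $2T$ is bounded in probability, uniformly in $n$. In bounded time, information crosses only a stochastically bounded number of edges, because it must follow successive clock rings. So for fixed $T$, the law of the restarted environment on the window converges as $n\to\infty$, and distant windows are asymptotically independent.

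Letting $T\to\infty$ proves convergence and spatial mixing. Invariance holds because the limit does not depend on the sequence of base points. ∎

### 6.2 Homogenization

**Lemma 16.** There is $D\in(0,\infty)$ with the following property. For each $n$, let $(g,f)$ be a random periodic solution of (14) on levels $a_n,\dots,a_n+s_n$, where $s_n\to\infty$. Let $\operatorname{Av}$ denote the average over vertices and over these steps. Assume that $\operatorname{Av}\mathbb E|g_v^{k-1}|^{3/2}$ is bounded. Let $Z_v^k$ be uniformly bounded random periodic weights that differ by $o(1)$, uniformly, at neighbouring space-time points. Then
$$\operatorname{Av}\mathbb E\big[Z_v^k(f_v^k-Dg_v^{k-1})\big]\to0 .$$

*Proof.* Let $\mathcal S$ be the vector space of integrable solutions of (14) under $\mathbf P$ that are shift-covariant functions of $\omega$.

*In $\mathcal S$, $\mathbf Eg=0$ implies $\mathbf Ef=0$.* Choose $W$ with $\nabla\nabla^+W=g^0$. By spatial ergodicity, $W_u=o(u^2)$ almost surely. Composing the kernels $P$, as in (7), gives
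$$\sum_{k=1}^bf_0^k=\mathrm E_QW_Q-W_0=o(b)\quad\text{almost surely},$$
because $\mathrm E_QQ^2\le Cb$. The ergodic theorem in time gives $\mathbf Ef=0$.

*Limit points lie in $\mathcal S$.* View $(\omega,g,f,Z)$ from a uniformly random vertex and step. By the moment bound, every subsequence has a further subsequence that converges locally in law, with $g$ and $f$ uniformly integrable. The limit is stationary and satisfies (14). Its environment has law $\mathbf P$, and its weight $Z$ is constant in space and time.

By linearity, $\big(\mathbb E[Zg\mid\omega],\mathbb E[Zf\mid\omega]\big)$ belongs to $\mathcal S$. Its two means are the limits of $\operatorname{Av}\mathbb E[Zg]$ and $\operatorname{Av}\mathbb E[Zf]$.

*Definition of $D$.* Apply this to $g=\nabla\chi$ on levels $0,\dots,n$, with $Z=1$. The moment bound follows from Lemma 12(c), (11), Proposition 11 and the inequality $\|g\|_{3/2}\le\|g/\tau\|_2\|\tau\|_6$. We obtain an element of $\mathcal S$ with $\mathbf Eg=1$. Define $D$ as its value of $\mathbf Ef$. By (11), $D\in[c,C]$.

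By the first step and linearity, $\mathbf Ef=D\,\mathbf Eg$ throughout $\mathcal S$. The second step now proves the lemma. ∎

Let $S_t=e^{tD\partial_x^2}$ be the heat semigroup on $\mathbb R/\mathbb Z$. For a function $\varphi$ on $\mathbb R/\mathbb Z$, write $\varphi_n=(\varphi(x/n))_x$.

**Lemma 17.** Let $\varphi,\zeta$ be smooth, $t>0$ and $s=\lfloor tn^2\rfloor$. Uniformly in $k\ge s$,
$$\tfrac1n\langle\varphi_n,K^{k,s}\zeta_n\rangle\to\int\zeta\,S_t\varphi\quad\text{in }L^1 .$$

*Proof.* Put $w^i=K^{k-s+i,i}\zeta_n$, $\ g^i=n\nabla w^i$ and $f^i=n\mathcal F_{k-s+i}w^{i-1}$. The entries of $w^i$ are uniformly bounded. Lemma 12(a) and Proposition 11 give the moment bound required in Lemma 16.

Let $\varphi^i=S_{(s-i)/n^2}\varphi$. Telescoping, summation by parts and Taylor's formula give
$$\tfrac1n\langle\varphi_n,w^s\rangle-\tfrac1n\langle\varphi_n^0,\zeta_n\rangle=n^{-3}\sum_{i=1}^s\sum_v(\varphi^i)'(v/n)\,\big(Dg_v^{i-1}-f_v^i\big)+o(1),$$
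with the error measured in $L^1$. Apply Lemma 16 with $Z_v^i$ equal to $(\varphi^i)'(v/n)$ times the sign of the double sum. It shows that the right side tends to zero in $L^1$, for every sequence $k=k_n$. ∎

### 6.3 Gaussian fluctuations

**Proposition 18.** Let $N=N_n\ge n^3$ and $\sigma^2=1/(2D)$. Then the interpolation of $z^\kappa/\sqrt n$ converges in law to $\sigma(\beta-\int\beta)$.

*Proof.* By (13), it suffices to identify the limit of $X_n=n^{-3/2}\langle\varphi_n,z^\kappa\rangle$ for real trigonometric polynomials $\varphi$ of mean zero. For large $n$, the entries of $\varphi_n$ sum to zero.

Fix $L\ge1$. With probability tending to one, $\kappa>Ln^2$. Condition on such a value $\kappa=k$, and put
$$\psi_s=(K^{k,s})^{\mathsf T}\varphi_n,\qquad\hat\psi_s=(S_{s/n^2}\varphi)_n .$$
The gradient of $X_n$ with respect to $\eta^{k-s}$ is $n^{-3/2}B_{k-s}^{\mathsf T}\psi_s$. We claim that
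$$n^{-3}\sum_{s<Ln^2}\mathbb E|\psi_s-\hat\psi_s|^2\to0 .\tag{15}$$

By Lemma 12(b), Proposition 11 and Cauchy–Schwarz, the average over $s<Ln^2$ of $\mathbb E\sum_v|(\nabla\psi_s)_v|$ is bounded. So convolving $\psi_s$ with a smooth kernel of width $\varepsilon n$ changes its entries by $O(\varepsilon)$ on average. By Lemma 17, the entries of the convolution approach those of the convolution of $\hat\psi_s$. All entries are uniformly bounded, so letting $n\to\infty$ and then $\varepsilon\to0$ proves (15).

The matrix $B^{\mathsf T}$ is stochastic with exponentially decaying entries, and $\hat\psi_s$ is smooth at scale $n$. Hence (15) also holds with $B_{k-s}^{\mathsf T}\psi_s$ in place of $\psi_s$.

For the older noise, write $\psi_s=\sum_x\varphi(x/n)\big((K^{k,s})^{\mathsf T}\mathbf e_x-\frac1n\big)$. Lemma 13 gives $\mathbb E|\psi_s|^2\le C_\varphi n^4s^{-3/2}$, so
$$n^{-3}\sum_{Ln^2\le s<k}\mathbb E|\psi_s|^2\le C_\varphi L^{-1/2}.$$

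Now define
$$\hat X_n=n^{-3/2}\sum_{s<Ln^2}\langle\hat\psi_s,\eta^{k-s}-1\rangle .$$
By (1) and the last two estimates, $\limsup_n\mathbb E(X_n-\hat X_n)^2\le C_\varphi L^{-1/2}$. By Lindeberg's theorem, $\hat X_n$ converges to a centred Gaussian of variance $\int_0^L\int(S_t\varphi)^2\,dx\,dt$.

Let $L\to\infty$. Then $X_n$ converges to a centred Gaussian of variance
$$\frac1{2D}\sum_{r\ne0}\frac{|\hat\varphi(r)|^2}{(2\pi r)^2}=\sigma^2\operatorname{Var}\int_0^1\varphi\beta,$$
where $\hat\varphi(r)$ are the Fourier coefficients of $\varphi$. ∎

### 6.4 Proof of Theorem 2

It remains to pass from arrival times to loads. Take any $N_n\ge n^3$. Fix $r\in\mathbb R$, and let $k'=\kappa+\lfloor r\sqrt n\rfloor$.

The laws of $k'$ and $k'-1$ are within $o(1)$ of that of $\kappa$ in total variation. So the tightness in (13) holds at all three levels. By (4), between these levels the average of $z$ over a block of $\lfloor\varepsilon n\rfloor$ edges changes by $o(1)$ in probability. Therefore $z^{k'}$ and $z^{k'-1}$ are uniformly within $o(\sqrt n)$ of $z^\kappa$, in probability.

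Also $t_{k'}-t_\kappa=r\sqrt n+o(\sqrt n)$ in probability, and
$$\min(y_{v-1}^{k'-1},y_v^{k'-1})\le\theta_v^{k'}\le y_v^{k'} .$$
It follows that
$$\max_v\big|\theta_v^{\kappa+\lfloor r\sqrt n\rfloor}-t_\kappa-r\sqrt n-z_v^\kappa\big|=o(\sqrt n)\quad\text{in probability}.$$
Now $h_v(t)\ge k'$ exactly when $\theta_v^{k'}\le t$. Apply the last display on a fine finite grid of values of $r$, and use the bound on $O_\kappa$ in (13). We obtain
$$\sup_{t_\kappa\le t\le t_{\kappa+1}}\max_v|h_v(t)-\kappa+z_v^\kappa|=o(\sqrt n)\quad\text{in probability}.\tag{16}$$
Since $z^\kappa$ has sum zero, (16) also holds with $h_v(t)-\bar h(t)$ in place of $h_v(t)-\kappa$.

Let $\Psi$ be bounded and Lipschitz on $C(\mathbb R/\mathbb Z)$, and let $H_n^t$ be the rescaled load profile at time $t$. For fixed $n$, the ergodic theorem and $t_N/N\to1$ give
$$\mathbb E\int_{t_\kappa}^{t_{\kappa+1}}\Psi(H_n^t)\,dt=\frac1N\,\mathbb E\int_{t_1}^{t_{N+1}}\Psi(H_n^t)\,dt\longrightarrow\mathbb E_{\nu_n}\Psi(H_n)\qquad(N\to\infty).$$
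Choose $N_n\ge n^3$ so large that the error is at most $1/n$.

As $n\to\infty$, we have $t_{\kappa+1}-t_\kappa\to1$ in $L^2$. By (16) and Proposition 18, the left side tends to $\mathbb E\Psi\big(-\sigma(\beta-\int\beta)\big)$. The bridge is symmetric, so $H_n\Rightarrow\sigma(\beta-\int\beta)$.

Theorem 1 gives convergence of all moments. The two asymptotic formulas follow from $\mathbb E\max\beta=\sqrt{\pi/8}$. ∎

## 7. What remains open

We identify $\sigma=(2D)^{-1/2}$ through the effective diffusivity $D$, but we have no closed form for it. The simulations in [BF] fit a gap of about $1.85\sqrt n$, which corresponds to $\sigma\approx1.5$.

Peres has suggested that on general graphs the greedy gap matches that of the Gaussian free field up to a logarithmic factor (see [BF]). Our theorems confirm this on the cycle, with no logarithmic loss. Lemma 6 is one-dimensional, and the question remains open for tori of dimension at least two.
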